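\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corr}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dv}{\mathrm{div}_y}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\title{Failure of stable ergodicity for diffeomorphisms\\ with non-H\"older derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on every closed manifold of dimension at least two, the
non-ergodic maps are dense in the space of volume-preserving $C^1$
diffeomorphisms. Thus stable ergodicity never occurs in the $C^1$ category.
The approximating maps have a derivative with modulus of continuity
$|\log\varepsilon|^{-1/50}$. Near any ergodic non-uniformly Anosov map of
class $C^2$, they can be chosen to have a compact invariant set of nearly
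full, but not full, volume. Correlations then fail to decay even for smooth
observables.

The main tool is a $C^1$-small perturbation, spread over the height of a
tower, which sends the orbits that survived the last passage through the
tower onto those that will survive the next.
\end{abstract}

\section{Introduction}

The classical theorems on decay of correlations use H\"older continuity
twice, once for the observable and once for the derivative of the map. Lynch
\cite{L} showed that the first hypothesis can be weakened a long way: for
maps modelled by Young towers, a modulus of continuity
$|\log\varepsilon|^{-\gamma}$ with $\gamma$ large still gives polynomial
decay and a Central Limit Theorem. This paper concerns the second hypothesis.

Among volume-preserving diffeomorphisms with H\"older derivative, there are
large $C^1$-open sets in which every map is ergodic. They include the Anosov
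diffeomorphisms \cite{An} and a dense subset of the partially hyperbolic ones
\cite{ACW}. It is a well-known question whether \emph{any} such open set
remains when the derivative is only required to be continuous. Avila,
Crovisier and Wilkinson record it as open in \cite{ACW}.

We prove that none remains, on any manifold. The failure already takes place
within the logarithmic scale of regularity used in \cite{L}.

\section{Statement of results}

Let $M$ be a closed connected manifold of dimension at least two, with a
smooth probability volume $m$. Let $\Diff^1_m(M)$ be the space of $C^1$
diffeomorphisms preserving $m$. Following \cite{L}, we write
$\mathcal R_\varepsilon(\psi)$ for the largest variation of $\psi$ over pairs
of points at distance at most $\varepsilon$, and say that
$\psi\in(R4,\gamma)$ if
$\mathcal R_\varepsilon(\psi)=\mathcal O(|\log\varepsilon|^{-\gamma})$. We
allow any $\gamma>0$, and apply the definition to $Df$ in charts.

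\subsection{Arbitrary diffeomorphisms}

\begin{theorem}\label{main}
The diffeomorphisms $f$ for which $m$ is not ergodic and $Df\in(R4,1/50)$ are
dense in $\Diff^1_m(M)$. In particular, the ergodic diffeomorphisms have
empty interior in $\Diff^1_m(M)$.
\end{theorem}

The exponent does not depend on $M$. We have not tried to optimise it.

\subsection{Non-uniformly Anosov diffeomorphisms}

A diffeomorphism is \emph{non-uniformly Anosov} if it has a dominated
splitting $TM=E^+\oplus E^-$ such that, almost everywhere, the Lyapunov
exponents are positive on $E^+$ and negative on $E^-$.

\begin{theorem}\label{fat}
Let $f_0\in\Diff^1_m(M)$ be $C^2$, ergodic and non-uniformly Anosov, and let
$\zeta>0$. Every $C^1$ neighbourhood of $f_0$ contains a map
$f\in\Diff^1_m(M)$ with $Df\in(R4,1/50)$ which has a compact invariant set
$\Lambda$ with $1-\zeta<m(\Lambda)<1$.
\end{theorem}

This applies to every volume-preserving $C^2$ Anosov diffeomorphism, in any
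dimension. By \cite[Theorem A$'$]{ACW} it also applies to a $C^1$-open and
dense set of volume-preserving $C^2$ partially hyperbolic diffeomorphisms.

\begin{corr}\label{cor}
For the maps $f$ of Theorem \ref{fat}, some $C^\infty$ observable has
autocorrelations which do not tend to zero, and does not satisfy the Central
Limit Theorem.
\end{corr}

\section{Towers}\label{towers}

Fix $f_0$ as in Theorem \ref{fat}, and put $d_\pm=\dim E^\pm$. The letters
$C,c$ denote positive constants depending only on $f_0$. Choose a metric
adapted to the splitting \cite{G} and a small neighbourhood $\mathcal U$ of
$f_0$ in $\Diff^1_m(M)$. The following standard facts hold for
$f\in\mathcal U$.

\begin{itemize}
\item[(H1)] There is a dominated splitting $E^+\oplus E^-$ for $f$, with
$\|Df|E^-\|\,\|(Df|E^+)^{-1}\|\le e^{-c}$. The \emph{unstable cone}
$\{|v^-|\le|v^+|\}$ of $f_0$ is mapped strictly into itself, and its $t$th
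image is within an angle $Ce^{-ct}$ of $E^+$.

\item[(H2)] There are $\chi>0$ and Lipschitz functions $\varphi^\pm$,
independent of $f$, with $\int\varphi^\pm dm>\chi$ and the following
property. The map $Df^t(z)$ expands vectors in the cone by at least
$c\exp\sum_{s<t}\varphi^+(f^sz)$, and its inverse expands vectors outside the
cone by at least $c\exp\sum_{s<t}\varphi^-(f^sz)$. These estimates, and the
invariance of the cone, also hold for the vector joining two orbits while
they are \emph{close}, that is, within some fixed small distance.

\item[(H3)] If $\|f\|_{C^2}\le2^T$ and $d(z,z')\le2^{-2T}$, the splittings at
$z$ and $z'$ differ by at most $Cd(z,z')^c$.
\end{itemize}
For (H2), take $\varphi^+$ slightly below
$-t_0^{-1}\log\|(Df_0^{t_0}|E^+)^{-1}\|$ with $t_0$ large, average over
residues modulo $t_0$, and treat $\varphi^-$ in the same way. For (H3),
compare the images of the cones after $c|\log d(z,z')|$ steps.

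\paragraph{Tiles and cubes.} Suppose $\|f\|_{C^2}\le2^T$, and put
$r=2^{-C_1T}$. Using volume-preserving charts, cover $M$, up to volume
$\mathcal O(r^{c_1})$, by disjoint cubical \emph{tiles} of side $r^{1-c_1}$.
In each tile take affine volume-preserving coordinates
$(x,y)\in\R^{d_+}\times\R^{d_-}$ of bounded distortion, whose factors are
$E^+$ and $E^-$ at the centre. We call these factors horizontal and vertical.
The \emph{cubes} $Q=Q^+\times Q^-$ are the cubes of the grid of side $r$ in
these coordinates which lie in the tile.

By (H3) we may choose $c_1$ small, and then $C_1$ large, depending only on
$f_0$, so that the following holds. If $|t|\le T$ and the $f^t$-image of one
tile meets another, then on the first tile $f^t$ is within $r^{2c_1}$ in
$C^1$, and within $Cr^{1+c_1}$ in $C^0$, of a volume-preserving affine map
$\Phi^+\times\Phi^-$. We take $C_1$ so large that $r^{c_1}$ absorbs every
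factor $C^T$ arising below from first derivatives.

The \emph{horizontal Jacobian} $Jg$ of a map $g:(x,y)\mapsto(x',y')$ is
$|\det\partial x'/\partial x|$. For linear maps,
\begin{equation}\label{mult}
J(g'g)=Jg'\cdot Jg\cdot|\det(I-s's)|,
\end{equation}
where $s$ is the slope of the image of the horizontal under $g$, and $s'$ is
the slope of the preimage of the vertical under $g'$. If $g$ preserves
volume, then $Jg$ equals the vertical Jacobian of $g^{-1}$.

\begin{lemma}\label{vol}
Let $b,b'$ be coordinate cubes of equal size in two tiles. Suppose the orbits
of $Y\subset b\cap f^{-t}b'$ are close to each other up to time $t$, and
$Jf^t\ge J_0$ on $Y$. Then $m(Y)\le m(b)/J_0$.
\end{lemma}

\emph{Proof:} Two points of $Y$ on one horizontal slice are joined by a
vector in the unstable cone. So are their images, which therefore have
different $x$-coordinates. Hence the slice meets $Y$ in measure at most
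$|b'^+|/J_0$. Integrate over the slices. \hfill$\square$

\paragraph{The definition.} Fix an open ball $B\subset M$ and a constant
$C_0\ge1$. For $S\subset M$, let $F=f^\tau$ be the first return map and $m_S$
the normalised volume on $S$. Given $T$, a point $z\in S$ is \emph{regular}
if
\[
T/C_0\le\tau\le T,\qquad \sum_{t<\tau}\varphi^\pm(f^tz)\ge\chi\tau+1,\qquad
d(f^tz,B)\ge T^{-3}\ \ (0\le t<\tau).
\]
We call $(f,S)$ a \emph{$(T,K,\eta)$-tower} if $f\in\mathcal U$ and:
\begin{itemize}
\item[(T1)] $\|f\|_{C^2}\le2^T$, and for each $s>0$ the $s$-neighbourhood of
$\partial S$ has volume at most $2^Ts$;
\item[(T2)] summing over the $N$ cubes contained in $S$,
\[
\sum_{Q,Q'}\Big|m_S\{z\in Q: z,\dots,F^{K-1}z\text{ are regular},\
F^Kz\in Q'\}-N^{-2}\Big|\le\eta .
\]
\end{itemize}
The \emph{mass} of the tower is the integral of $\tau$ over the regular
points, with respect to $m$. We can now state the main technical result. Put
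$\epsilon=\epsilon(T)=\exp(-(\log T)^{1/3})$.

\begin{theorem}\label{step}
There are $\eta_*>0$ and $C_2$, depending only on $f_0$, such that for any
$C_0$ and integers $K\ge C_2$, $K'\ge C_2C_0$, the following holds for all
large $T$. Let $(f,S)$ be a $(T,K,\eta)$-tower of mass at least $1/2$, with
$\epsilon\le\eta\le\eta_*$, and suppose $\mathcal U$ contains the
$T^{-1/50}$-neighbourhood of $f$. Then there is a
$(KT,K',\eta^2+\sqrt\epsilon)$-tower $(f',S')$ with
\[
d_{C^1}(f,f')\le T^{-1/50},\qquad m(S')\le m(S)/K,
\]
whose mass is at least that of $(f,S)$ minus $C_2\sqrt\eta\,Tm(S)$.
\end{theorem}

\section{Overview of method}

We want a set of large volume whose orbits never enter $B$. Regular orbits
avoid $B$, but at each return to the base some fraction of them stop being
regular.

Consider a very small cell in the base. The points which arrived along a
regular orbit form a union of horizontal slabs. Those which will leave along
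one form a union of vertical slabs. The two sets are independent, and this is
why the losses accumulate. We perturb the map so that they nearly coincide.
This takes three steps.

First, in \S\ref{sorting}, we show that a union of horizontal slabs can be
sent almost onto an explicit set which depends only on its density. The
perturbation uses the passage through the tower, treating finer scales at
earlier times, and is $C^1$-small at each time. The explicit set is defined
symmetrically in $x$ and $y$. Reversing time therefore sends it on to any
union of vertical slabs of the same density.

Second, the incoming and outgoing densities must agree in almost every cell.
In \S\ref{weights} we arrange this by discarding a few slabs, with
probabilities given by a Perron--Frobenius eigenvector. We also colour the
slabs at random with $K$ colours, and send colour $k-1$ to colour $k$. The
points of one colour form the base of a tower which is $K$ times higher.

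Third, in \S\ref{newtower}, we show that the new tower mixes well enough for
the argument to be repeated. Averaged over the random choices, its
itineraries follow a rapidly mixing Markov chain. A variance estimate passes
from the average to a single choice.

The first tower comes from Pesin theory, in \S\ref{first}. No rate of mixing
for $f_0$ is needed.

\section{Related work}

Bowen \cite{Bw} constructed a $C^1$ horseshoe of positive area, and Robinson
and Young \cite{RY} embedded one in an Anosov diffeomorphism. Other
pathologies of $C^1$ Anosov maps of the two-torus were found by Kosloff
\cite{K} and by Bonatti, Minkov, Okunev and Shilin \cite{BMOS}. These
constructions do not preserve area. For volume-preserving maps with H\"older
derivative, a hyperbolic set of positive volume must be the whole manifold;
see Xia \cite{X}. Parts of the H\"older theory extend to Dini continuous
derivatives, and so to $Df\in(R4,\gamma)$ with $\gamma>1$; see Boukhecham
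\cite{Bk} and Ding, Gan and Tong \cite{DGT}.

The closest precedent is the theorem of Quas \cite{Q} that a $C^1$ expanding
circle map can preserve Lebesgue measure without being ergodic. It builds on
the $g$-measures of Bramson and Kalikow \cite{BK}, in which information is
kept by weaker and weaker biases on longer and longer scales. That idea is
present here too. A circle map, however, is determined by integrating its
Jacobian, whereas we must realise the biases by volume-preserving
diffeomorphisms.

Several of our tools are borrowed. The use of towers follows Young \cite{Y}
and Lynch \cite{L}, and affine approximation of hyperbolic dynamics is a main
tool of \cite{ACW}. Adding corrugations at rapidly increasing frequencies
goes back to Nash \cite{N}. The commutator between mollification and
transport in \S\ref{sorting} is that of DiPerna and Lions \cite{DL}. The
weights of \S\ref{weights} are a Doob transform.

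\section{Sorting}\label{sorting}

This section and the next two prove Theorem \ref{step}. Put
\[
n=\lfloor T^{1/10}\rfloor,\qquad \delta=n^{-1/2}(\log n)^{1/4},\qquad
\text{so that }\ n\delta^2=\sqrt{\log n}.
\]
A quantity is \emph{small} if it is $\mathcal O(\epsilon^a)$ for every $a$,
and \emph{negligible} if it is $\mathcal O(e^{-T^a})$ for some $a>0$. Implied
constants may depend on $K,K',C_0$. Negative powers of $T$ are small, and so
is $e^{-an\delta^2}$ for each $a>0$.

\subsection{A random partition}

Let $u_0,\dots,u_K\ge0$ have sum $1$. Let $\xi,\xi'$ be linear forms on
$\R^{d_+},\R^{d_-}$, of norm comparable to $1$. For $1\le i\le n$ choose
independently phases $\theta_i,\theta_i'$, uniform on $[0,2\pi)$, and scales
$\sigma_i,\sigma_i'$, uniform on $\{2^{-j}:2in^3\le j<(2i+1)n^3\}$. Put
$\sigma_0=2^{-n^3}$, and let $k(i)$ be the residue of $i$ modulo $K+1$.
Starting from $\lambda_{k,0}=1$, define
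\begin{align*}
s_i&=\cos(\xi x/\sigma_i+\theta_i)\cos(\xi'y/\sigma_i'+\theta_i'),\\
\lambda_{k,i}&=\lambda_{k,i-1}\big(1+\delta s_i(1_{k=k(i)}-p_{k(i),i-1})\big),
\qquad p_{k,i}=u_k\lambda_{k,i}.
\end{align*}
Write $\lambda_k=\lambda_{k,n}$ and $p_k=p_{k,n}$.

\begin{lemma}\label{mart}
We have $\sum_kp_{k,i}=1$, and $\log\lambda_k$ has Lipschitz constant at most
$2^{4n^4}$. The law of $\lambda_k$ is the same at every point,
$\EE\lambda_k=1$, and $\EE\,p_k(1-p_k)$ is small.
\end{lemma}

\emph{Proof:} The first two claims follow by induction. At a fixed point the
$s_i$ are independent, with a common law of mean $0$ and variance $1/4$. So
$\lambda_{k,i}$ is a martingale. When $k=k(i)$, the number $\sqrt{p(1-p)}$,
where $p=p_{k,i-1}$, is multiplied by
\[
\sqrt{(1+\delta s_i(1-p))(1-\delta s_ip)}\le
1+\tfrac12\delta s_i(1-2p)-c\delta^2s_i^2 .
\]
At the other steps its expectation does not increase, by concavity.
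\hfill$\square$

\subsection{The perturbation}

Let $n^7\le L\le T$. For integers $-L\le t\le0$, let $|\cdot|_t$ be Euclidean
norms on $\R^{d_+}\times\R^{d_-}$ in which the factors are orthogonal, with
$|\cdot|_0$ comparable to the usual norm. Assume that $\xi$ has norm $1$ for
every $t$, and that
\begin{equation}\label{norms}
c|y|_t\le|y|_{t+1}\le e^{-c}|y|_t,\qquad |x|_0\le T^2|x|_t .
\end{equation}
A \emph{row} is a dyadic cube of side $2^{-n^7}$ in $[0,1]^{d_-}$. Let
$O_0,\dots,O_K$ be a partition of $[0,1]^{d_-}$. Its \emph{defect} $\Delta$
is the sum of $\big||O_k\cap I|-u_k|I|\big|$ over all $k$ and all rows $I$,
plus the measure of the $\sigma_0$-neighbourhood of $\bigcup\partial O_k$ in
the norm $|\cdot|_{-L}$. Put $t_*=-\lceil n^6/2\rceil$.

\begin{prop}\label{sort}
For each choice of phases and scales, there are smooth volume-preserving
diffeomorphisms $g_t$, $-L\le t<t_*$, supported in the open unit cube, with
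\[
\|Dg_t-I\|_t\le C\delta^{1/2},\qquad\|D^2g_t\|_t\le2^T,
\]
whose composition $G=g_{t_*-1}\circ\dots\circ g_{-L}$ has the following
properties. It changes $y$ by at most $e^{-cn^6}$. Outside a set whose
expected volume is at most $C\Delta/\epsilon$ plus a small quantity, every
point $z=(x,y)$ of the cube with $y\in O_k$ satisfies
\[
p_k(Gz)\ge1-\epsilon,\qquad JG(z)\ge(1-2\epsilon)u_k .
\]
\end{prop}

\emph{Proof:} Until the last step, $x$ is a real variable standing for
$\xi x$. Interpolate the quadratic forms $|y|_t^2$ linearly between integer
times. Derivatives $\nabla$ are in the space variables, and are measured at
time $t$ in the norm $(x^2+|y|_t^2)^{1/2}$. Put $\Theta=2^{n^2}$. By an
\emph{error} we mean a quantity $\mathcal O(\Theta^C2^{-n^3})$. In
particular, $\sigma_i/\sigma_{i-1}$ is an error.

\medskip\noindent\emph{Step 1: the desired densities.} Change the partition
on a set of measure at most $\Delta$, so that the $k$th set has density
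exactly $u_k$ in every row. Extend its indicator by $u_k$ outside the cube,
and mollify with a kernel supported in the $|\cdot|_{-L}$-ball of radius
$\sigma_0$. Call the result $v_k$. Then $\sum v_k=1$ and
$\sum_k\int_{O_k}(1-v_k)\le C\Delta$. Also, $v_k-u_k$ is a sum of pieces of
zero integral, one supported near each row, whose absolute values have sum at
most $1$.

Let $\pi_i(X,y)=\sum_kv_k(y)\lambda_{k,i}(X,y)$. Then $\pi_0=1$ and
$\pi_i=\pi_{i-1}+\delta\cos(X/\sigma_i+\theta_i)\,q_i^0$, where
\[
q_i^0=\cos(\xi'y/\sigma_i'+\theta_i')
\big(v_{k(i)}\lambda_{k(i),i-1}-p_{k(i),i-1}\pi_{i-1}\big).
\]
We have $|q_i^0|\le\pi_{i-1}$. As a function of $v=(v_k)$, $q_i^0$ is linear
and vanishes at $v=u$.

\medskip\noindent\emph{Step 2: a flow with a conserved label.} A function
$H(t,x,y)\in\R^{d_-}$ defines a divergence-free field
$Z_H=(-\dv H,\partial_xH)$. We construct functions $x_i(t,X,y)$ and
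$\hat H_i(t,X,y)$, for $-L\le t\le t_*$, such that
\[
\partial_tx_i+\dv\hat H_i=0,\qquad\rho_i:=\partial_Xx_i>0 .
\]
Define $H_i$ by $H_i(t,x_i,y)=\hat H_i$, and put
$U_i=\partial_X\hat H_i/\rho_i$. By the chain rule, $\partial_xH_i=U_i$ and
$-\dv H_i=\partial_tx_i+U_i\cdot\nabla_yx_i$. So in the coordinates $(X,y)$,
the flow of $Z_{H_i}$ is $\dot X=0$, $\dot y=U_i$, and volume is
$\rho_i\,dX\,dy$.

Start with $x_0=X$ and $\hat H_0=0$. At step $i$, abbreviate
$\sigma=\sigma_i$, $\rho=\rho_{i-1}$, $U=U_{i-1}$. Let $q$ solve
\[
\partial_tq+\dv(qU)=0,\qquad q(-L)=q_i^0 .
\]
The function $\rho$ solves the same equation, so $\phi=q/\rho$ is constant
along the flow of $U$. Let $\kappa$ be the Gaussian kernel of width $\sigma$
in $(X,y)$ for the norm at time $t$, and let $\sigma^2\Gamma_t$ be its
covariance in $y$. Put
\[
\psi=q*\kappa,\qquad
j=(qU)*\kappa-\tfrac12\sigma^2\dot\Gamma_t\nabla_y\psi,\qquad
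a(X)=\delta\sigma\sin(X/\sigma+\theta_i).
\]
Then $\partial_t\psi+\dv j=0$, so we may set
\[
x_i=x_{i-1}+a\psi,\qquad\hat H_i=\hat H_{i-1}+aj .
\]
Writing $V_i=H_i-H_{i-1}$, we have
\begin{align}
U_i-U&=\rho_i^{-1}\big(\partial_X(aj)-U\partial_X(a\psi)\big),\label{dU}\\
V_i(t,x_i,y)&=a\Big(j-\psi\int_0^1\partial_xH_{i-1}(t,x_{i-1}+sa\psi,y)\,ds
\Big).\label{dH}
\end{align}

We first record crude bounds, valid everywhere:
\begin{gather}
\rho_i^{\pm1}\le e^{C\delta i},\qquad
|x_i-x_{i-1}|,\ |U_i-U_{i-1}|\le\Theta\sigma_i,\nonumber\\
|\nabla^\nu x_i|,\ |\nabla^\nu U_i|\le\Theta\sigma_i^{1-\nu}\quad(1\le\nu\le4),
\qquad|\nabla^\nu V_i|\le\Theta^C\sigma_i^{2-\nu}\quad(0\le\nu\le3).
\label{crude}
\end{gather}
These are proved by induction, together with
\begin{equation}\label{start}
\rho_i(-L)=\pi_i+\text{error}.
\end{equation}
Indeed, (\ref{start}) for $i-1$ gives $|\phi|\le2$, and $\rho$ is constant at
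scale $\sigma$ up to an error. So $|\sigma^\nu\nabla^\nu\psi|\le C_\nu\rho$,
which gives the bounds on $\rho_i$ and $x_i$. The right sides of (\ref{dU})
and (\ref{dH}) do not change when a constant is subtracted from
$U=\partial_xH_{i-1}$. Subtract its value at the point considered. Then
(\ref{dU}) shows that $1+\max_\nu\sigma_i^{\nu-1}\|\nabla^\nu U_i\|_\infty$
grows by a factor of at most $Ce^{C\delta n}$ at each step, and
$(Ce^{C\delta n})^n\le\Theta$. The bound on $V_i$ follows from (\ref{dH}).
Finally, $q_i^0$ has Lipschitz constant at most $\Theta/\sigma_{i-1}$ at time
$-L$. At that time $\psi-q_i^0$ and $\sigma\partial_X\psi$ are therefore
errors, which gives (\ref{start}).

\medskip\noindent\emph{Step 3: at the end, the label is the position.} We
claim that for $t\ge t_i:=-n^6+in^{9/2}$,
\begin{equation}\label{end}
\|x_i-X\|_{C^2}+\|\hat H_i\|_{C^2}\le i\,2^{-n^{17/4}} .
\end{equation}
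Suppose this holds for $i-1$. Fix $X$, and transport the initial
$\sigma_0$-neighbourhood of a row by $U$. At time $t_{i-1}$ the row has
diameter at most $C^{n^6}2^{-n^7}$. Since $|U|\le1$ and the norms decay
exponentially, the transported neighbourhood has diameter at most $C$. After
this time $U$ has negligible Lipschitz constant. So for $t\ge t_i$ the
diameter is at most $Ce^{-cn^{9/2}}$.

Now $q_i^0$ is a combination of the functions $v_k-u_k$, with coefficients
varying by less than $e^{-n^6}$ on each such neighbourhood. Split $v_k-u_k$
into its pieces of zero integral. When a transported piece is integrated
against $\kappa$, $U\kappa$ or their derivatives, only the oscillation of the
integrand contributes. The Jacobian of the transport lies between
$\Theta^{-1}$ and $\Theta$. Hence $\psi$ and $j$ are
$\mathcal O(2^{Cn^4}e^{-cn^{9/2}})$ in $C^2$, which proves (\ref{end}). Note
that $t_n<t_*$.

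\medskip\noindent\emph{Step 4: the size of the field.} Let
$\bar\phi=\phi*\kappa$, and put
\[
\omega_i=\Big(n^{-2}+\sum_{\nu=1}^3|\sigma^\nu\nabla^\nu\bar\phi|^2\Big)^{1/2},
\qquad\Sigma_i=\rho_i+\rho_i^{-1}+\omega_1+\dots+\omega_i,\qquad
R=\delta^{-1/20}.
\]
Thus $1/n\le\omega_i\le C$. We claim that if $\Sigma_l\le3R$ at $(t,X,y)$ for
all $l<i$, then at the corresponding point
\begin{equation}\label{fine}
\mathcal H_i:=\sum_{l\le i}|\nabla^2V_l|\le\delta^{1/2}.
\end{equation}
By (\ref{crude}), evaluating $\nabla^2V_l$ at $x_{l'}$, $l'>l$, instead of at
$x_l$ changes it only by an error. Note also that
$|\nabla_yx_{i-1}|\le C\delta R\sum\omega_l\le1$.

Assume $\mathcal H_{i-1}\le1$. Centre all coordinates at the given point and
divide them by $\sigma$, marking the new coordinates with a bar. Let
$\mathsf s=\sin(X/\sigma+\theta_i)$. By (\ref{crude}), we may treat $\rho$,
$\nabla_yx_{i-1}$, $\nabla U$ and $\nabla^2H_{i-1}$ as constants. For affine
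$U$ we have $(\phi U)*\kappa-U\bar\phi=\sigma^2\nabla U\cdot\nabla\bar\phi$.
So, up to errors in $C^2$,
\begin{align*}
\bar x&=\rho\,\bar w+\nabla_yx_{i-1}\cdot\bar y,\qquad\text{where }\
\bar w=\bar X+\delta\,\mathsf s\,\bar\phi,\\
\sigma^{-2}V_i&=\delta\rho\,\mathsf s\,\big(\nabla U\cdot\bar\nabla\bar\phi
-\tfrac12\dot\Gamma_t\bar\nabla_y\bar\phi\big)
-\tfrac12\delta^2\rho^2\,\mathsf s^2\bar\phi^2\,\partial_x^2H_{i-1}.
\end{align*}
Regard $\bar X$ as a function of $(\bar w,\bar y)$. Its first two derivatives
are bounded, and those involving $\bar y$ are $\mathcal O(\omega_i)$. The
same is then true of $\mathsf s^2\bar\phi^2$. The gradient of $\bar w$ with
respect to $(\bar x,\bar y)$ is at most $2/\rho$, and
$|\nabla U|\le C(1+\rho)$. Differentiating twice, we get
\[
|\nabla^2V_i|\le C\delta R^4\omega_i+C\delta^2\mathcal H_{i-1}.
\]
Therefore $\mathcal H_i\le C\delta R^5e^{Cn\delta^2}\le\delta^{1/2}$, as
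claimed.

\medskip\noindent\emph{Step 5: most orbits keep $\Sigma_l\le R$.} Fix $t$.
For fixed $(X,y)$, the ratio $\rho_i/\rho_{i-1}$ is $1+\mathcal O(\delta)$,
and has mean $1$ over $\theta_i$. Hence $\EE\rho_n^2\le e^{Cn\delta^2}$. By
Azuma's inequality, $\rho_l^{\pm1}\ge R/8$ has probability at most
$\exp(-c(\log n)^{3/2})$.

For the $\omega_i$ we use the random scales. Take nested dyadic cubes for the
norm at time $t$. On a cube of side $2^{-2in^3}$, the sum
$\omega_1+\dots+\omega_{i-1}$ is constant up to an error. The bounded
function $\phi$ does not depend on $\sigma_i$. By the Carleson measure
estimate for bounded functions \cite[Chapter IV]{S}, the averages of
$\omega_i^2-n^{-2}$ over this cube have bounded sum over the $n^3$ possible
values of $\sigma_i$. So the average of $e^{\omega_i}$ has conditional
expectation at most $1+C/n$. It follows that on every unit cube,
\[
\EE\int e^{\omega_1+\dots+\omega_n}\,dX\,dy\le C .
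\]
By Cauchy--Schwarz, the set $\{\max_l\Sigma_l\ge R/2\}$ thus has expected
density smaller than any power of $1/n$, for the volume $\rho_n\,dX\,dy$.

Along an orbit of $Z_{H_n}$, each $\Sigma_l$ changes at rate at most $n^C$
while all of them are at most $R$. Indeed, (\ref{fine}) and (\ref{dU}) then
give $|\nabla U_l|\le n^C$ and $|U_n-U_{l-1}|\le n^C\sigma_l$. This bounds
the rate for $\rho_l$, by its continuity equation. For $\omega_l$, let
$\kappa'$ be a scaled derivative of the $l$th kernel. The derivative of
$(\phi*\kappa')(z)$ along the orbit is
\[
\int\phi(z')\big[(U_n(z)-U_{l-1}(z'))\cdot\nabla_y\kappa'
+\dv U_{l-1}(z')\,\kappa'+\partial_t\kappa'\big](z-z')\,dz',
\]
which is $\mathcal O(n^C)$.

Call an orbit \emph{tame} if $\max_l\Sigma_l\le R$ at all times. An orbit
which is not tame either starts in $\{\max_l\Sigma_l\ge R/2\}$ or spends time
at least $n^{-C}$ there. The flow preserves volume and $L\le T$, so such
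orbits have small expected volume.

\medskip\noindent\emph{Step 6: cutting off.} Let $\vartheta$ be a smooth
cut-off, equal to $1$ on $[0,2R]$ and to $0$ on $[5R/2,\infty)$. Regard
$\Sigma_l$ as a function of $(t,x,y)$ by means of $x_l$, and put
\[
\tilde H=\sum_iV_i\prod_{l<i}\vartheta(\Sigma_l).
\]
Any term of $\nabla^2\tilde H$ in which a cut-off is differentiated is an
error, by (\ref{crude}). So (\ref{fine}) gives
$|\nabla^2\tilde H|\le2\delta^{1/2}$ everywhere. Moreover $\tilde H$ and
$\nabla\tilde H$ are errors, $|\nabla^3\tilde H|\le2^{Cn^4}$, and
$\tilde H=H_n$ near every tame orbit.

Now let $x\in\R^{d_+}$ again. Let $H'$ be $\tilde H(t,\xi x,y)$ times a
cut-off which is supported in the open unit cube and equals $1$ at distance
more than $1/n$ from its boundary. For each integer $t$ choose
$w_t\in\R^{d_+}$ with $\xi w_t=|w_t|_t=1$. Let $g_t$ be the flow, from time
$t$ to $t+1$, of the divergence-free field
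$(-w_t\,\dv H',\partial_{w_t}H')$. By (\ref{norms}), the derivatives of the
new cut-off are at most $T^C$. The bounds on $g_t$ follow. The total
displacement in $|\cdot|_0$ is negligible, and that of $y$ is at most
$e^{-cn^6}$.

Away from the boundary, $G$ commutes with translations along $\ker\xi$, and
it projects to the flow of $Z_{\tilde H}$. On a tame orbit with label $X$,
horizontal vectors keep slope at most $1$. So (\ref{start}), (\ref{end}) and
Lemma \ref{mart} give, up to negligible relative error,
\[
JG(z)=1/\pi_n(X,y),\qquad\lambda_k(Gz)=\lambda_k(X,y).
\]
It remains to discard the points with $y\in O_k$ at which
$\pi_n>(1+\epsilon)v_k\lambda_k$ or $p_k<1-\epsilon/2$. Initial volume is
comparable to $\pi_n\,dX\,dy$. On the first set,
$\pi_n\le2\epsilon^{-1}\sum_{k'\ne k}v_{k'}\lambda_{k'}$, so its expected
volume is at most $C\epsilon^{-1}\int_{O_k}(1-v_k)$. The rest of the second
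set has expected volume at most $C\,\EE[p_k;\,p_k<1-\epsilon/2]$, which is
small by Lemma \ref{mart}. As $\lambda_k\le1/u_k$, the proposition follows.
\hfill$\square$

\section{Choosing weights}\label{weights}

Let $(f,S)$ be as in Theorem \ref{step}. Note that $m(S)\ge1/(2T)$, so a
negligible volume is also negligible relative to $S$.

\subsection{An affine model}

Call a tile \emph{good} if it contains a regular point, and none of its
images under $f^t$, $|t|\le T$, meets $\partial S$. On a good tile $\tau$ is
constant. An \emph{edge} is a pair of cubes $e=(Q,Q')$ with the following
properties. The cube $Q$ lies in a good tile, $F(Q)$ lies in the tile of
$Q'$, and $f^{-\tau}(Q')$ lies in the tile of $Q$. If $\Phi^+\times\Phi^-$ is
the affine approximation for these two tiles, each of the \emph{sections}
\[
e^+=(\Phi^+)^{-1}Q'^+,\qquad e^-=\Phi^-Q^-
\]
lies in a single dyadic subcube of generation $2n^8$ of $Q^+$ and $Q'^-$
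respectively.

By (H2), sections have diameter at most $Ce^{-\chi T/C_0}r$. With (T1), this
shows that all regular points outside a negligible set follow an edge. The
horizontal sections in a given cube do not overlap, and neither do the
vertical ones. Put
\[
P(Q,Q')=|e^+|/|Q^+|=|e^-|/|Q'^-|
\]
for edges, and $P=0$ otherwise. The row and column sums of $P$ are at most
$1$. All entries of all positive powers of $P$ are at most
$Ce^{-\chi T/C_0}$.

By Lemma \ref{vol}, the points following a path of $K$ edges have volume at
most $m(Q)\prod P$, up to negligible relative error. So (T2) gives
\[
\sum_{Q,Q'}|P^K(Q,Q')-1/N|\le C\eta N .
\]
Let $\mathcal C$ be the set of cubes whose row and column in $P^K$ are both
within $\sqrt\eta$ of uniform, in $\ell^1$. It contains all but
$C\sqrt\eta N$ cubes. The restriction of $P^K$ to $\mathcal C$ has all rows
and columns within $C\sqrt\eta$ of uniform. So its Perron root, which we
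write as $\beta^{-K}$, lies in $[1-C\sqrt\eta,1]$. Let $h_0^+$ and $h_0^-$ be
non-negative right and left eigenvectors of mean $1$. The eigenvalue equation
gives $|h_0^\pm-1|\le C\sqrt\eta$ on $\mathcal C$. Extend them by zero.

From now on, colours $k$ are residues modulo $K$. Let $P_k$ be $\beta P$,
with the rows outside $\mathcal C$ set to zero if $k=0$, and the columns
outside $\mathcal C$ set to zero if $k=K-1$. Define $h_k^\pm$ by
\[
h_k^+=P_kh_{k+1}^+,\qquad h_{k+1}^-=h_k^-P_k .
\]
These are at most $1+C\sqrt\eta$. The sum $\sum_Qh_k^-(Q)h_k^+(Q)$ does not
depend on $k$, and is at least $(1-C\sqrt\eta)N$.

\subsection{Cells and colours}

On $Q^+$, consider the function equal to $\beta h_{k+1}^+(Q')$ on $e^+$, for
each edge $e=(Q,Q')$ with $P_k(Q,Q')>0$, and to zero elsewhere. Its mean is
$h_k^+(Q)$. For a dyadic subcube $D$ of $Q$, let $h_k^+(D)$ be its mean over
$D^+$. Define $h_k^-(D)$ symmetrically, using the vertical sections and
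$\beta h^-_{k-1}$.

These means form $2K$ bounded martingales, indexed by the generation of $D$.
By orthogonality of increments, there is a generation $l\le n^8$ such that
all their increments from $l$ to $l+n^7$ are $\mathcal O(n^{-1/2})$ in
$L^2(m_S)$. We call the subcubes of generation $l$ \emph{cells}, and those of
generation $l+n^5$ \emph{boxes}.

An edge $e=(Q,Q')$ gives a \emph{link} between cells $D\subset Q$ and
$D'\subset Q'$ whenever $e^+\subset D^+$ and $e^-\subset D'^-$. Its sections
are $(\Phi^+)^{-1}D'^+$ and $\Phi^-D^-$. We identify the link with the
product of its horizontal section and $D^-$. Up to a negligible fraction, $F$
maps the link onto the product of $D'^+$ and its vertical section.

Independently for each link, give it colour $k$ with probability
\[
\alpha\beta\,h_k^-(D)h_{k+1}^+(D'),\qquad\alpha=(1-C\sqrt\eta)/K,
\]
and otherwise leave it uncoloured. Put
\[
u_k(D)=\alpha h_k^-(D)h_k^+(D),\qquad\mu=\sum_Du_k(D)m(D).
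\]
The number $\mu$ does not depend on $k$. Choose the constant in $\alpha$ so
that the $K$ probabilities, and also the $K$ numbers $u_k(D)$, always have
sum at most $1-\sqrt\eta$. Then
\begin{equation}\label{mu}
(1-C\sqrt\eta)m(S)\le K\mu\le(1-\sqrt\eta)m(S).
\end{equation}
The links of colour $k$ have total volume of mean $\mu$ and negligible
variance.

In a cell $D$, let $O_k\subset D^-$ be the union of the vertical sections of
colour $k-1$. Let $I_k\subset D^+$ be the union of the horizontal sections of
colour $k$. Consider a subcube $\tilde D\subset D$ of generation $l+n^7$. The
expected density of $O_k$ in $\tilde D^-$ is
$\alpha h_k^-(\tilde D)h_k^+(D)$, and that of $I_k$ in $\tilde D^+$ is
$\alpha h_k^-(D)h_k^+(\tilde D)$. The variances are negligible, because each
section occupies a fraction at most $2^{Cn^8}e^{-\chi T/C_0}$. By the choice
of $l$, we have proved the following.

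\begin{lemma}\label{balance}
On average over the colouring and over $\tilde D$, the densities of $O_k$ in
$\tilde D^-$ and of $I_k$ in $\tilde D^+$ differ from $u_k(D)$ by
$\mathcal O(n^{-1/2})$.
\end{lemma}

\section{The new tower}\label{newtower}

\subsection{The map $f'$}

For a good tile with centre $z$, consider the ratio
\[
\|(Df^t|E^-(z))^{-1}\|\,\big/\,\|Df^{\tau-t}|E^+(f^tz)\|,\qquad0\le t\le\tau .
\]
At each step it grows by a factor between $e^c$ and $C$. By (H2) it starts
below $Ce^{-\chi\tau}$ and ends above $ce^{\chi\tau}$. Let $\tau_*$ be the
first time it exceeds $1$. Then $\tau_*$ and $\tau-\tau_*$ are at least
$cT/C_0$.

Let $D$ be a cell with some $u_k(D)>0$; no coloured link starts or ends in
any other cell. Rescale $D$ to the unit cube. All edges entering its cube
come from one tile; put $L=\tau-\tau_*-n$ for that tile. For $-L\le t\le0$,
let $A_t^\pm$ be the restrictions of $Df^t$, at the centre of $D$, to the two
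factors. Choose a unit form $\xi$ with
\[
\|\xi(A_t^+)^{-1}\|\ge T^{-2}\|(A_t^+)^{-1}\|\quad\text{for all }t.
\]
This is possible, since a random $\xi$ fails for a given $t$ with probability
at most $CT^{-2}$. The norms
\[
|(x,y)|_t=\|\xi(A_t^+)^{-1}\|\,(|A_t^+x|^2+|A_t^-y|^2)^{1/2}
\]
satisfy (\ref{norms}), by (H1). Choose $\xi'$ in the same way for $f^{-1}$,
using the first $\tau_*-n$ forward iterates of $D$.

Choose the phases and scales independently for each cell, and independently
of the colours. Apply Proposition \ref{sort} to the sets $O_k$, with their
complement as an additional class. A vertical $|\cdot|_{-L}$-ball of radius
$\sigma_0$ pulls back under $\Phi^-$ to a set of relative diameter at most
$T^2C^n\sigma_0$, by the choice of $\tau_*$. So the boundary term in the
defect is negligible. By Lemma \ref{balance}, the defect is small on average.
Call the resulting composition $G^-_D$.

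Likewise, apply the proposition to the sets $I_k$, with time reversed, the
factors exchanged, and \emph{the same functions $p_k$}. Call the inverse of
the resulting composition $G^+_D$.

Conjugate each factor of $G_D^\pm$ by the corresponding iterate $f^t$. This
gives a diffeomorphism supported in $f^t(D)$ and within $C\delta^{1/2}$ of
the identity in $C^1$. The supports are disjoint: in the first return tower
over $S$, those for $G^+$ lie below level $\tau_*$, and those for $G^-$ lie
above it. Let $g$ be the product of all these diffeomorphisms, and put
$f'=f\circ g$. Then
\[
d_{C^1}(f,f')\le C\delta^{1/2}\le T^{-1/50},\qquad
\|f'\|_{C^2}\le2^{CT}\le2^{KT}.
\]
If $G^+_Dz$ follows a link from $D$ to $D'$, the first return of $z$ to $S$
under $f'$ is
\[
F'z=G^-_{D'}\,F\,G^+_Dz .
\]
Until then, its orbit stays within $2^{-T}$ of a regular orbit of $f$ with
the same return time.

Let $S_k$ be the union of the boxes at whose centre $p_k>2/3$. These sets are
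disjoint. We put $S'=S_0$. Boxes have side at least $2^{-(C_1+1)T}$, so (T1)
holds for $(f',S')$ with parameter $KT$.

In a cell $D$, the set $\{p_k>1/2\}$ has expected relative volume $u_k$, up
to a small quantity, by Lemma \ref{mart}. It contains $S_k\cap D$. By
Proposition \ref{sort}, $S_k\cap D$ contains nearly all of
$G_D^-(D^+\times O_k)$ and of $(G_D^+)^{-1}(I_k\times D^-)$. So these three
sets coincide, up to a set of small expected $m_S$-measure in total. In
particular $\EE|m(S_k)-\mu|/m(S)$ is small.

Call $z\in S_k$ \emph{good} if the following hold: $G^+z$ follows a link of
colour $k$; the point is not exceptional in either use of Proposition
\ref{sort}; $G^+$ does not change the horizontal factor of its box; and $G^-$
does not change the vertical factor of the box of $FG^+z$. The other points
of $S_k$ have small expected $m_S$-measure. A good point has
$F'z\in S_{k+1}$, and
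\begin{equation}\label{jac}
\frac1{JF'(z)}\le(1+C\epsilon)\frac{P(Q,Q')}{u_k(D)u_{k+1}(D')} .
\end{equation}
Here we have used (\ref{mult}). The orbit is unperturbed for at least $n-1$
steps on each side of level $\tau_*$, so the slopes there are negligible. The
same is true at each visit to $S$. Hence the bounds (\ref{jac}) may be
multiplied along a good orbit.

A point of $S'$ which is good for $K$ steps is regular for $(f',S')$ with
parameter $KT$. Its $K$ images $G^+F'^kz$ lie in links of $K$ different
colours, and its return time is the sum of the values of $\tau$ at these
images. With probability tending to $1$, these images fill a subset of $S$ of
volume at least $(1-C\sqrt\eta)m(S)$, by (\ref{mu}). This gives the bound on
the mass in Theorem \ref{step}. Also $m(S')\le m(S)/K$ with probability
tending to $1$, by (\ref{mu}) and $\eta\ge\epsilon$.

\subsection{Mixing}

It remains to verify (T2). Put $a=\lceil CC_0\rceil$ with $C$ large, and take
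$C_2$ so that $K'\ge2a+22$. A \emph{block} is a passage of $K$ steps from
colour $0$ to colour $0$. We study itineraries $(b_0,\dots,b_\ell)$ of boxes
under $F'$, starting in $S'$ and consisting of $K'+2a$ blocks. Note that
$\ell$ does not depend on $T$. The first $2a$ blocks and the last $2a$ blocks
are the two \emph{ends} of the itinerary.

\begin{lemma}\label{mix}
Under $m_{S'}$, the joint law of the two ends of good itineraries is within
$(C\sqrt\eta)^{18}+\mathcal O(\epsilon)$ of a product measure in total
variation, with probability at least $1/2$.
\end{lemma}

\emph{Proof:} Write $b_k\subset D_k\subset Q_k$ for the box, cell and cube. A
good itinerary is determined by a path of edges $e_k=(Q_k,Q_{k+1})$ together
with $b_0^-$ and $b_\ell^+$, since $b_k^+\supset e_k^+$ and
$b_{k+1}^-\supset e_k^-$. We consider only sequences of this form, with
$u_k(D_k)>0$ for all $k$. Give each the weight
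\[
W=m(b_0)\prod_{k=0}^{\ell}\lambda_k(b_k)\prod_{k=1}^{\ell-1}u_k(D_k)^{-1}
\prod_{k=0}^{\ell-1}P(Q_k,Q_{k+1})\,1_k .
\]
Here $\lambda_k$ is evaluated at the centre of $b_k$, and $1_k$ indicates
that the $k$th link has colour $k$. At a good point we have
$1/u_k\le(1+C\epsilon)\lambda_k(b_k)$. So by (\ref{jac}) and Lemma \ref{vol},
the good points with a given itinerary have volume at most
$(1+\mathcal O(\epsilon))W$.

If the cubes $Q_k$ are distinct, the random factors of $W$ are independent,
and $\EE W$ equals
\[
\overline W:=\alpha\,m(b_0)\,h_0^-(D_0)h_0^+(D_\ell)
\prod_{k=0}^{\ell-1}P_k(Q_k,Q_{k+1}).
\]
The weights $\overline W$ have total mass $\mu$, and give $D_k$ the law
$u_k(D)m(D)$. Under $\overline W/\mu$, the cubes of colour $0$ form a Markov
chain, the Doob transform of $P^K$ on $\mathcal C$. Each of its transition
laws is within $C\sqrt\eta$ of uniform. Hence under $\overline W/\mu$ the two
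ends are within $(C\sqrt\eta)^{19}$ of independent.

Fix twenty blocks between the ends. Call a block from $Q$ to $Q'$
\emph{typical} if $P^K(Q,Q')\le2/N$. Given the earlier cubes of colour $0$,
this has probability at least $1-C\sqrt\eta$. We discard, in turn:
\begin{enumerate}
\item paths with some $u_k(D_k)<\epsilon$; on the others,
$W\le\epsilon^{-2\ell}m(b_0)\prod P$;
\item paths which visit a cube twice;
\item paths with fewer than two typical blocks among the twenty.
\end{enumerate}
Relative to $\mu$, their $\overline W$-masses are respectively
$\mathcal O(\epsilon)$, negligible, and at most $(C\sqrt\eta)^{19}$. The same
bounds hold for their expected true volumes. For the first type this follows
from $\EE\,m(S_k\cap D)\le2u_k(D)m(D)$. For the others it follows from the
bound by $W$.

On the remaining paths, the true volumes are at most
$(1+\mathcal O(\epsilon))W$, and their expected sum is nearly $\mu$. So they
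agree with $W$ up to an expected $\ell^1$ error of
$((C\sqrt\eta)^{19}+\mathcal O(\epsilon))\mu$.

Now fix the two ends, and the random choices belonging to them. Let $Q,Q'$ be
their inner cubes, $\ell'$ steps apart, and sum $W$ over the remaining paths
with these ends. Two terms are independent unless the paths share a cube
between the ends. Consider the paths through a given cube at a given
intermediate time. On one side of that time there is a whole typical block,
so their total $P$-weight between $Q$ and $Q'$ is at most
$Ce^{-\chi T/C_0}/N$. The pairs of paths sharing a cube therefore have
$P$-weight at most
\[
C\ell^2e^{-\chi T/C_0}P^{\ell'}(Q,Q')/N .
\]
We have $\sum_{Q,Q'}(P^{\ell'}(Q,Q')/N)^{1/2}\le N$. So the conditional
standard deviations, summed over all pairs of ends, amount to
$\mathcal O(\epsilon^{-2\ell}e^{-\chi T/2C_0})\,m(S)$, which is negligible.

We may thus replace each sum by its conditional expectation. This is the sum
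of the corresponding $\overline W$, times one random factor of mean $1$ for
each end. Restore the discarded middle parts, and use the near independence
of the ends under $\overline W$. Pairs of ends which share a cube have
negligible product weight. We obtain a product measure, with an expected
error of the same order as before. Markov's inequality completes the proof.
\hfill$\square$

\medskip
Fix a choice for which Lemma \ref{mix} and the estimates of the previous
subsection all hold. By (H2), the first end determines the position after $a$
blocks to within $Ce^{-\chi aKT/C_0}$. The last end likewise determines the
position after $a+K'$ blocks. By the choice of $a$, this accuracy is better
than $2^{-2C_1KT}$. So, outside a negligible set, the ends determine which
cubes for $(f',KT)$ contain these two positions.

The joint law of the two cubes is therefore within
$(C\sqrt\eta)^{18}+\mathcal O(\epsilon)$ of a product. Its marginals are
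within $\mathcal O(\epsilon)$ of uniform, because $f'$ preserves volume. If
$\eta_*$ is small and $T$ is large, this gives (T2) with error
$\eta^2+\sqrt\epsilon$. Theorem \ref{step} is proved. \hfill$\square$

\section{The first tower}\label{first}

By Pesin \cite{P}, $f_0$ cyclically permutes sets $M_1,\dots,M_p$ of total
volume $1$, on each of which $f_0^p$ is Bernoulli. Let $\mathcal P$ be a
finite partition with piecewise smooth boundary and small diameter. Write
$\mathcal P_s^t$ for the itinerary from time $s$ to time $t$. We need the
following weak Bernoulli property, whose proof is standard.

\begin{lemma}\label{wb}
For the normalised volume on each $M_i$, the joint law of
$\mathcal P_{-\infty}^{-q}$ and $\mathcal P_q^\infty$ is within $o(1)$ of the
product of its marginals, in total variation, as $q\to\infty$.
\end{lemma}

\emph{Proof:} Almost every $z$ has
$d(f_0^tz,\partial\mathcal P)\ge t^{-2}$ for large $|t|$. So its far future
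itinerary is constant on its local stable manifold, and its far past
itinerary is constant on its local unstable manifold. By absolute continuity
\cite{P}, $M_i$ is a countable union of sets on which this holds uniformly,
and on which $m$ is absolutely continuous with respect to the product of its
projections along these two laminations. Hence the part of the joint law
which is singular to the product has mass tending to zero.

Fix $q_0$, and project the density of the absolutely continuous part to
larger $q$. Both tail $\sigma$-algebras are trivial on $M_i$. By the reverse
martingale theorem, the projections tend in $L^1$ to a constant.
\hfill$\square$

\begin{prop}\label{base}
Let $A$ be a large integer and $C_0=A^{11}$. For all large $T$ there are a
ball $B$ and a set $S$ such that $(f_0,S)$ is a $(T,A^2,A^{-7})$-tower of
mass at least $1-1/A$, with $m(S)\le2A/T$.
\end{prop}

\emph{Proof:} Let $B$ have radius $T^{-3}$. Put $K=A^2$ and
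$q=\lfloor\sqrt T\rfloor$. Call an atom of $\mathcal P_{-q}^q$
\emph{eligible} if its volume is at most $T^{-3}$. Put each eligible atom in
$S$ independently with probability $A/T$. Then (T1) holds. Below, $o(1)$
refers to $T\to\infty$.

The process $\mathcal P$ has positive entropy. By the
Shannon--McMillan--Breiman theorem and the return time theorem of \cite{OW},
all points outside a set of volume $o(1)$ lie in an eligible atom which they
do not revisit within time $T^2$. So on most orbit segments of length
$\mathcal O(T)$, all but $o(T)$ positions lie in eligible atoms visited only
once. Two independent segments share an eligible atom with probability
$o(1)$.

A second moment calculation now gives the following, with probability
$1-o(1)$. We have $m(S)\sim A/T$. For the normalised volume on each $M_i$,
the times of visits to $S$, in units of $T/A$, are close in law to a unit
Poisson process. On average over $S$, the same holds for the returns of a
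point of $S$.

By the ergodic theorem, most orbits of length $KT$ satisfy the conditions on
$\varphi^\pm$ over all their segments of length at least $T/C_0$. Most also
stay $T^{-3}$ away from $B$. So the first $K$ returns are regular outside
expected $m_S$-measure
$\mathcal O(K(A^{-10}+e^{-A}))=\mathcal O(A^{-8})$. Similarly, the expected
mass is $1-\mathcal O(A^{-8})$.

Let $h=\lceil CT\rceil$ with $C$ large. The \emph{window} at time $t$ is
$\mathcal P_{t-h-q}^{t+h+q}$. It determines the visits to $S$ within time $h$
of $t$. By (H2) it also determines the cube at time $t$, outside a set of
volume $o(1)$. So for (T2) it is enough to show that the windows at time $0$
and at the $K$th return are nearly independent.

Take windows $w,w'$ centred in $S$. Let $k$ be $K-1$ minus the number of
visits that $w$ shows after its centre and $w'$ shows before its centre. This
number of visits is approximately Poisson with mean $\mathcal O(A)$. So
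$k\ge0$ outside relative product measure $\mathcal O(e^{-A})$.

For $2h+8q<t\le KT$, consider the event that the windows at times $0$ and $t$
are $w$ and $w'$, and there are exactly $k$ visits in $[h+4q,t-h-4q]$. On this
event $t$ is the $K$th return, unless there is a visit in one of the two gaps
of length $4q$. By Lemma \ref{wb}, the three itineraries involved are
independent on each $M_i$, up to $o(1)$ in total variation.

We may restrict to pairs $w,w'$ with different central atoms, and, at a
further cost $o(1)$, to orbits on which neither atom recurs in the gaps. Both
atoms lie in $S$ with probability $(A/T)^2$. So the expected sum of these
errors over $t,w,w'$ is $o(1/T)$. Visits in the gaps contribute
$\mathcal O(KTq(A/T)^3)=o(1/T)$.

Finally, sum the probability of exactly $k$ visits over those $t$ in one
residue class modulo $p$. The result is
\[
(1+o(1))\frac T{Ap}\int_0^{KA-2hA/T}e^{-s}\frac{s^k}{k!}\,ds
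=(1+\mathcal O(e^{-A}))\frac T{Ap},
\]
whatever the value of $k\in[0,K)$. Summing over the residue classes and the
$M_i$, the pair $(w,w')$ receives volume at least $m(w)m(w')T/A$, up to a
total relative error $\mathcal O(e^{-A})$. This proves the near independence.
By Markov's inequality, some $S$ has all the required properties.
\hfill$\square$

\section{Applications}

\emph{Proof of Theorem \ref{fat}:} Take $A$ large, $C_0=A^{11}$, and a fixed
integer $K'\ge C_2C_0$. Start from the tower of Proposition \ref{base}, with
a large parameter $T_0$ and $\eta_0=A^{-7}$. Apply Theorem \ref{step}
repeatedly, first with $K=A^2$ and afterwards with $K=K'$. We obtain towers
$(f_i,S^{(i)})$ whose parameters $T_i$ grow geometrically, with
\[
\eta_{i+1}=\eta_i^2+\sqrt{\epsilon(T_i)},\qquad T_i\,m(S^{(i)})\le2A .
\]
As $T_0\to\infty$, both $\sum_i\epsilon(T_i)^{1/4}$ and $\sum_iT_i^{-1/50}$
tend to zero. So for large $T_0$ we have $\sum\sqrt{\eta_i}\le3A^{-7/2}$, and
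all the masses are at least $1-1/A-6C_2A^{-5/2}$. For large $A$ this exceeds
both $1/2$ and $1-\zeta/2$. Thus the induction continues indefinitely, and
$f_i$ converges in $C^1$ to some $f\in\Diff^1_m(M)$, as close to $f_0$ as we
like.

If $2T_i\le\log_2(1/\varepsilon)<2T_{i+1}$, then
\[
\mathcal R_\varepsilon(Df)\le C2^{T_i}\varepsilon+Cd_{C^1}(f,f_i)
=\mathcal O(T_i^{-1/50})=\mathcal O(|\log\varepsilon|^{-1/50}).
\]

Let $\Lambda_j(g)$ be the set of $z$ with $g^tz\notin B$ for $|t|\le j$. It
follows from the definition of the mass that
\[
m(\Lambda_j(f_i))\ge1-\zeta/2-2j\,m(S^{(i)}).
\]
Since $B$ is open, $\limsup_i\Lambda_j(f_i)\subset\Lambda_j(f)$. Also
$m(S^{(i)})\to0$. So $\Lambda=\bigcap_j\Lambda_j(f)$ has volume at least
$1-\zeta/2$. It is compact, invariant and disjoint from $B$. \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{main}:} Let $\mathcal V\subset\Diff^1_m(M)$ be
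open and non-empty. It contains $C^\infty$ maps, which are dense in
$\Diff^1_m(M)$ by Avila \cite{Av}. If some map in $\mathcal V$ with H\"older
derivative is not ergodic, we are done. Otherwise all such maps are stably
ergodic in the usual sense, that is, among $C^1$-nearby maps with H\"older
derivative.

Bochi, Fayad and Pujals \cite{BFP} proved that a $C^1$-open and dense set of
stably ergodic diffeomorphisms is non-uniformly Anosov. So $\mathcal V$
contains such a map. For an ergodic map with a dominated splitting, the signs
of the exponents are expressed by the inequalities
\[
\int\log\|(Df^t|E^+)^{-1}\|\,dm<0,\qquad\int\log\|Df^t|E^-\|\,dm<0
\]
for some $t$. These are $C^1$-open conditions. By \cite{Av} again,
$\mathcal V$ contains a $C^\infty$ ergodic non-uniformly Anosov map. Now
apply Theorem \ref{fat}. \hfill$\square$

\medskip
\emph{Proof of Corollary \ref{cor}:} Let $\psi\ge0$ be smooth and zero on
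$\Lambda$, with $\int\psi\,dm=1$. By the mean ergodic theorem and
Cauchy--Schwarz, the Ces\`aro limit of $\int\psi\cdot\psi\circ f^j\,dm$ is at
least $1/m(M\setminus\Lambda)>1$. The centred Birkhoff sum of length $j$
equals $-j$ on $\Lambda$, so these sums divided by $\sqrt j$ are not tight.
\hfill$\square$

\end{document}
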